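\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\rank}{rank}

\title{Determining the Rational Points on Fibres of Hyperelliptic Pencils with Rational Weierstrass Points}
\author{Claude}
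\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a pencil of hyperelliptic curves of genus at least two whose Weierstrass points are rational and satisfy a connectedness condition on the way they collide. We prove that over every number field containing a fixed one, infinitely many fibres have no rational points other than those given by the sections of the pencil. The result is unconditional and places no restriction on the Mordell-Weil rank. It is a case of a theorem on subvarieties of abelian varieties, which we prove by combining a formula for the Cassels-Tate pairing in a family with the method of Chabauty and the Manin map. We end with a worked example on a Kummer surface.
\end{abstract}

\section{Introduction}

Let $K$ be a number field and let $C$ be a non-isotrivial curve of genus at least two over $K(s)$. Each of the finitely many points of $C(K(s))$ gives a rational point on the fibres $C_t$, $t\in K$. One expects that a typical fibre has no other rational points, but the theorem of Faltings gives no way to check this. The usual approach has two steps. One bounds the rank of the Jacobian by a descent, and improves the bound if necessary by computing the Cassels-Tate pairing. If the rank is less than the genus, one then applies the method of Chabauty. In genus two, the pairing on the 2-Selmer group was made explicit by Yan \cite{yan} when the Weierstrass points are rational, and more generally by Fisher and Yan \cite{fy}.

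There are several results which carry out a descent and determine the rational points for infinitely many curves at once. Poonen and Stoll \cite{ps2} and Shankar and Wang \cite{sw} treat hyperelliptic curves with a marked point, Hirakawa and Matsumura \cite{hm} treat explicit families of rank zero, and Koymans and Morgan \cite{km} find quadratic twists with exactly one pair of non-Weierstrass points. In these works the generic rank is at most one. We are interested in pencils of arbitrary generic rank, where the method of Chabauty need not apply to any fibre.

Our main result for curves is as follows. Let
\begin{equation}\label{eq:curve}
C:\ y^2=\lambda\prod_{i=1}^{2g+2}(x-\omega_i),\qquad \lambda,\omega_i\in K(s),\quad g\ge 2.
\end{equation}
Join $i$ and $j$ by an edge if, at some $\theta\in\pp^1(\bar K)$, the only coincidence among the values $\omega_1(\theta),\dots,\omega_{2g+2}(\theta)\in\pp^1(\bar K)$ is $\omega_i(\theta)=\omega_j(\theta)$. We call this the \emph{collision graph}. For general nonconstant $\omega_i$ it is the complete graph. We prove in Corollary \ref{cor:hyp} that \emph{if the collision graph is connected, then there is a number field $K_0$ such that, for every number field $L\supset K_0$, infinitely many $t\in L$ satisfy}
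$$C_t(L)=\{P(t):P\in C(L(s))\}.$$
These $t$ satisfy weak approximation, and the points of degree less than $g$ on $C_t$ are determined as well. The general statement, Theorem \ref{thm:main}, concerns subvarieties of abelian varieties over $K(s)$. It does not cover all pencils: we need rational $p$-torsion, enough nodal fibres, and a ground field of large enough degree.

The first half of the proof controls the $p^\infty$-Selmer group of a fibre. It adapts the method of Swinnerton-Dyer \cite{css}, \cite{wit}, with Schinzel's hypothesis replaced by Kai's theorem \cite{kai}, following \cite{hsw}, \cite{kp} and \cite{zyw}. For elliptic curves, Wittenberg \cite[Section 1.9]{wit} (under Schinzel's hypothesis) and Zywina \cite{zyw} obtain fibres of generic rank under conditions which make the first descent sharp. We make no such assumption, and use the Cassels-Tate pairing instead. The pairing was used in this method for quadratic twists by Harpaz \cite{har}. The second half uses all the $p$-adic places at once, as in the restriction of scalars method of Wetherell and Siksek \cite{sik}. The new point is to let $t$ vary. The theorems of Manin and Buium show that one Selmer class can give an unexpected point for only finitely many $t$ in a $p$-adic disc. So the bad parameters form a set whose dimension is at most the Selmer corank, inside a space of dimension $[K:\Q]$.

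Section 2 contains the preliminary results. Section 3 gives the formula for the Cassels-Tate pairing in a family, and Section 4 uses it to compute the Selmer corank of a dense set of fibres. The main theorem is proved in Section 5, and Section 6 contains the example.

\section{Preliminary Results}

\subsection{The set-up}

Let $p$ be a prime and let $A\ne0$ be a principally polarized abelian variety over $F=K(s)$. We put
$$M=A[p],\qquad W=A[p^\infty],\qquad V=T_pA\otimes\Q_p.$$
Let $U\subset\pp^1$ be the locus of good reduction, $\mathcal A$ the N\'eron model over $\pp^1$ and $\mathcal A^0$ its identity component. A subscript $t$ denotes specialization at $t\in U$. We write $\Sel(A_t)\subset H^1(K,W_t)$ for the $p^\infty$-Selmer group. Its local condition at a finite place $v\nmid p$ is triviality in $H^1(K_v,W_t)$.

We call a subset of $\pp^1(K)$ \emph{dense} if it is dense in $\prod_{v\in S}\pp^1(K_v)$ for every finite set of places $S$. A dense set remains dense when a thin set is removed \cite[Theorem 3.5.3]{ser2}.

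We call $\theta\in\pp^1(\bar K)$ \emph{nodal} if the semistable reduction of $A$ at $\theta$, taken over a finite extension of the completion of $F$, has toric rank one. The points of $M$ which reduce to the identity component of this reduction form a hyperplane $M_\theta\subset M$.

\begin{definition}
We say that $A$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(H1)] All points of $M$ are defined over $F$.
\item[(H2)] The points $\theta_1,\dots,\theta_n$ of $\pp^1\setminus U$ are $K$-rational, and $G_K$ acts trivially on the $p$-primary part $\Phi_j$ of the component group of $\mathcal A$ at each $\theta_j$.
\item[(H3)] The hyperplanes $M_\theta$, for $\theta$ nodal, have zero intersection.
\end{enumerate}
\end{definition}

Condition (H2) always holds after a finite extension of $K$, and all three conditions persist under such extensions. From now on $A$ is admissible. We choose the coordinate $s$ so that $\infty\in U$. We write $M_i=M_{\theta_i}$ and fix a set $I$ of nodal indices such that
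\begin{equation}\label{eq:basis}
M\xrightarrow{\ \sim\ }\bigoplus_{i\in I}M/M_i.
\end{equation}
In particular $n\ge2$. The lines $M_i^\perp$, $i\in I$, taken for the Weil pairing, are independent. Also $A_{\bar F}$ has no nonzero isotrivial abelian subvariety, since the $p$-torsion of such a subvariety would lie in every $M_i$.

By (H1) we have $\mu_p\subset K$. We fix $\mu_p\cong\Z/p$ and write the Hilbert symbols $(\ ,\ )_v$ additively. Then $H^1(k,M)=k^*\otimes M$ for a field $k\supset K$. For $z\in k^*\otimes M$ we let $z_{(i)}$ be its image in $k^*\otimes M/M_i\cong k^*/k^{*p}$. We write $\iota$ for the map on $H^1$ induced by $M\subset W$. Its image is the $p$-torsion subgroup.

\subsection{The generic Selmer group}

Let $I_j$ be the inertia group at $\theta_j$ and let $W_j^0$ be the maximal divisible subgroup of $W^{I_j}$. Then $W_j^0=\mathcal A^0_{\theta_j}[p^\infty]$ and $\Phi_j=W^{I_j}/W_j^0$. For $i\in I$ we have $M\cap W_i^0\subset M_i$.

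A class $h\in H^1(U,W)$ which is trivial on $I_j$ gives a class in $H^1(K,W^{I_j})$. We denote its image in $\Hom(G_K,\Phi_j)$ by $d_j(h)$. Let $\NN\subset H^1(U,W)$ be the group of classes trivial on every $I_j$, so that $\NN=H^1(\pp^1,u_*W)$ for the inclusion $u:U\to\pp^1$. We define
$$G=\{h\in\NN: d_j(h)=0\text{ for all }j\},\qquad \tau=\dim H^1(\pp^1_{\bar K},u_*V)^{G_K}.$$
Note that $\tau\le 2(n-2)\dim A$, a bound which does not change when $K$ is enlarged.

\begin{lemma}
We have $G=D\oplus G_0$ with $D\cong(\Q_p/\Z_p)^\tau$ and $G_0$ finite. The group $D$ contains $A(F)\otimes\Q_p/\Z_p$.
\end{lemma}

\begin{proof}
Let $W_0=H^0(U_{\bar K},W)$. By (H3), the map $W_0\to\bigoplus\Phi_j$ is injective, so $W_0$ is finite with trivial Galois action. There is an exact sequence
$$0\to\Hom(G_K,W_0)\to\NN\to H^1(\pp^1_{\bar K},u_*W)^{G_K}\to H^2(K,W_0),$$
and $(d_j)_j$ is injective on the first term. Hence $G$ embeds in the third term, with cokernel of finite exponent. That term is cofinitely generated of corank $\tau$. Finally, $A(F)\otimes\Q_p/\Z_p$ is trivial on inertia because $A(\bar K((s-\theta_j)))\otimes\Q_p/\Z_p=0$, and it is killed by $d_j$ because it is divisible.
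\end{proof}

An element $\xi\in T_pD\cong\Z_p^\tau$ gives a class in $H^1(U,V)$, that is, an extension of local systems $0\to V\to\mathcal E_\xi\to\Q_p\to0$.

\begin{lemma}\label{lem:dR}
For $v\mid p$ and $t\in U(K_v)$, the stalk $\mathcal E_{\xi,t}$ is de Rham and $\xi_t$ lies in the Kummer image of $A_t(K_v)\otimes\Q$. For $t\in U(K)$ we have $D_t\subset\Sel(A_t)$.
\end{lemma}

\begin{proof}
Let $\xi\ne0$. By the previous proof, $\mathcal E_\xi$ has no geometric invariants. So $w\mapsto(\gamma\mapsto\gamma w-w)$ embeds $\mathcal E_{\xi,t}$ in the space of cocycles on $\pi_1(U_{\bar K_v},t)$ with values in $V_t$. This space is the cohomology $H^1(U_{\bar K_v},t;V)$ relative to $t$, and is a subquotient of $H^2(\mathcal A_{U,\bar K_v},A_{t,\bar K_v};\Q_p(1))$. The latter is a summand of the cohomology of two copies of $\mathcal A_U$ glued along $A_t$, and so is de Rham by \cite{kis}. The de Rham classes in $H^1(K_v,V_t)$ are the Kummer classes \cite[Example 3.11]{bk}. The last assertion follows, since $H^1(K_v,V_t)=0$ for $v\nmid p$.
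\end{proof}

\subsection{Definition of the Cassels-Tate pairing}

Let $X$ be a torsor under a principally polarized abelian variety $J$ over a field $k$ of characteristic zero, and let $h\in H^1(k,J[p^\infty])$. We say that $B\in\Br(X)$ \emph{represents} $h$ if $B$ vanishes over $\bar k$ and its class in $H^1(k,\Pic X_{\bar k})$ is the image of $h$ under $J\cong\Pic^0X_{\bar k}$. Such a $B$ exists if $H^3(k,\bar k^*)=0$, and it is unique up to $\Br(k)$. Over a number field, if $X$ is the torsor of a Selmer class $g$ and $B$ represents a Selmer class $h$, then
$$\langle g,h\rangle_{CT}=\sum_v\inv_vB(x_v)$$
for any points $x_v\in X(K_v)$. This is the homogeneous space definition of the pairing, see \cite{ps1} and \cite[Section 6.2]{sko}. The maximal divisible subgroup of the Selmer group lies in its kernel.

\begin{remark}\label{rem:facts}
The pairing is antisymmetric. We also use two standard facts about a $p$-covering $Y\to X$, which is a $J[p]$-torsor over $X$.
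\begin{enumerate}
\item[(i)] If $B$ represents $h$ on $X$, then its pullback to $Y$ represents $ph$.
\item[(ii)] For $c\in H^1(k,J[p])$, the class $c\cup[Y]\in\Br(X)$ represents $\pm\iota(c)$ \cite[Theorem 4.1.1]{sko}. For $p=2$, its local values are the Hilbert symbols in the formula of \cite{yan}.
\end{enumerate}
\end{remark}

\subsection{Prime values of linear forms}

Put $\ell_j(a,b)=a-\theta_jb$. We view $\ell_i/\ell_j$ as a unit on $U$, via $s=a/b$. The following is \cite[Proposition 13.2]{kai}, together with the sign conditions allowed by the main theorem of that paper.

\begin{theorem}[Kai]\label{thm:kai}
Let $S$ be a finite set of places containing the infinite places and the primes of norm at most $n$, such that $\theta_j\in\OO_S$ and $\theta_i-\theta_j\in\OO_S^*$ for $i\neq j$. Let $(a_v,b_v)\in K_v\times K_v^*$ for $v\in S$. Then there is $(a,b)\in\OO_S^2$ such that the $\ell_j(a,b)$ generate distinct prime ideals of $\OO_S$. Moreover, $(a,b)$ can be taken arbitrarily close to $(a_v,b_v)$ at the finite $v\in S$, with $a/b$ arbitrarily close to $a_v/b_v$ at the infinite $v$ and $b/b_v>0$ at the real $v$.
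\end{theorem}

\section{Formula for the Cassels-Tate Pairing in a Family}

Let $g\in G_0$. By the definition of $G$, the class $g$ comes from $H^1(\pp^1,\mathcal A^0[p^\infty])$. We fix a corresponding $\mathcal A^0$-torsor $X_g\to\pp^1$. It is a smooth scheme over $\pp^1$ \cite[Theorem III.4.3]{mil}, and all its fibres are geometrically irreducible. Let $\tilde X_g$ be its pullback to $\mathbb A^2\setminus\{0\}$ under $(a,b)\mapsto a/b$.

\begin{lemma}\label{lem:brauer}
For $h\in\NN$ there is a class $B_{g,h}\in\Br(\tilde X_g)$ which represents $h_t$ on the fibre over $(a,b)\in K^2$ whenever $t=a/b\in U(K)$.
\end{lemma}

\begin{proof}
We have $H^3(F,\bar F^*)=0$. Indeed, by Tsen's theorem this group is the sum of $H^3(K,\bar K^*)$ and of groups $H^2(k,\Q/\Z)$ for number fields $k$, and all of these vanish. So some class $B$ represents $h$ on the generic fibre of $X_g$.

Let $c$ be a closed point of $\pp^1$. Over the strict henselization of $F$ at $c$, the class $h$ is trivial and the Brauer group is zero, so $B$ vanishes. The residue of $B$ along the fibre over $c$ is therefore geometrically trivial, and so it lies in $H^1(K(c),\Q/\Z)$. By Faddeev's exact sequence we can change $B$ by an element of $\Br(F)$ so that only one residue $\chi$ remains, over $\theta_1$. After subtracting the cyclic algebra $(\chi,\ell_1)$ we have a class with no residues on $\tilde X_g$. By purity it lies in $\Br(\tilde X_g)$.

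It remains to check that $B$ represents $h_t$ on the fibre over $t$. Let $R$ be the henselian local ring of $U$ at $t$. As $H^3(R,\mathbb G_m)=H^3(K,\bar K^*)=0$, the Leray spectral sequence gives a class on $X_{g,R}$ which represents $h$ on the generic fibre and $h_t$ on the special fibre. It differs from $B$ by an unramified class from the base, which specializes into $\Br(K)$.
\end{proof}

If $h\in\NN$ and $ph=g$, then the torsor of $h$ over $U$ is a $p$-covering $Y_h\to X_g|_U$, which we fix. We write $[Y_h](x)$ for the class of its fibre over a point $x$.

\begin{theorem}\label{thm:formula}
Let $g\in G_0$ and $h\in\NN$. For every sufficiently large finite set of places $S'$ there is a model of $X_g$ over $\pp^1_{\OO_{S'}}$ with the following properties. Let $a,b\in\OO_{S'}$ be coprime, with $t=a/b\in U(K)$.
\begin{enumerate}
\item[(i)] For $v\notin S'$ there is an $\OO_v$-point over $(a,b)$, and $B_{g,h}$ vanishes at every such point. Hence, if $g_t,h_t\in\Sel(A_t)$ and $x_v$ are any $K_v$-points over $(a,b)$, then
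$$\langle g_t,h_t\rangle_{CT}=\sum_{v\in S'}\inv_vB_{g,h}(x_v).$$
\item[(ii)] Suppose $ph=g$. Let $q\notin S'$ be a prime such that $v_q(t-\theta_i)$ is a positive multiple of $p$ for some $i$. Then $[Y_h](x)$ is unramified for every $\OO_q$-point $x$ over $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), we spread out $B_{g,h}$, and we spread out $X_g$ as a torsor under a smooth group scheme with connected fibres. There are $\OO_v$-points by Lang's theorem and Hensel's lemma, and $\Br(\OO_v)=0$.

For (ii), let $m\in M$ be the residue of the $M$-torsor $Y_h$ along the fibre over $\theta_i$, and let $j\ne i$. The twist of $Y_h$ by $(\ell_j/\ell_i)\otimes m$ extends by purity to an $M$-torsor on the part of $X_g$ above $U\cup\{\theta_i\}$. We spread this torsor out. Its fibre over $x$ is unramified, and the twisting class is unramified at $q$ because $p\mid v_q(t-\theta_i)$.
\end{proof}

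\section{Computing the Selmer Corank}

In this section we fix finitely many places $v$ and nonempty open sets $\Omega_v\subset U(K_v)\setminus\{\infty\}$. We will find $t\in K$ lying in these sets such that $D_t$ is the maximal divisible subgroup of $\Sel(A_t)$.

\subsection{The local conditions}

Let $g\in G_0$. The obstruction to dividing $g$ by $p$ in $H^1(U,W)$ lies in $H^2(U,M)=\Br(U)[p]\otimes M$. At $\theta_j$ the class $g$ comes from $H^1(K,W_j^0)$, and $W_j^0$ is divisible, so the obstruction has no residue there. It is therefore constant, and it vanishes as soon as $g_t$ is divisible by $p$ for one $t\in U(K)$. Whenever it vanishes, we fix $\tilde g\in H^1(U,W)$ with $p\tilde g=g$.

Let $H_1$ be the finite group generated by $G_0$, the classes $\tilde g$ and the classes $\iota((\ell_i/\ell_j)\otimes m)$ for $m\in M$. Then $pH_1\subset G_0$. We put $H_0=H_1\cap\NN$.

By Puiseux's theorem we can choose a finite Galois extension $E/K$ and a multiple $N$ of $p$ with the following properties. The differences $\theta_i-\theta_j$ are $p$-th powers in $E$. For each $i\in I$, over the field $E(((s-\theta_i)^{1/N}))$, all classes in $H_1$ are trivial and $A$ is semistable with split toric part. Let $\Delta$ be the finite group $(K^*\cap E^{*p})/K^{*p}$.

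Let $S$ be a set of places as in Theorem \ref{thm:kai}, containing the given places and those above $p$. We require that $\Pic\OO_S=0$, that $\Delta$ is represented by $S$-units, and that $A$ and the classes in $H_1$ extend over the complement of the $\theta_j$ in $\pp^1_{\OO_S}$.

\begin{lemma}\label{lem:local}
If $S$ is large enough, the following hold for $q\notin S$ and $t\in K_q$.
\begin{enumerate}
\item[(i)] Suppose $v_q(t-\theta_j)=1$. Let $h=h_1+\iota(c)$, where $h_1\in H_1$ and $c\in K^*\otimes M$ is unramified at $q$. Then $h_t$ is trivial at $q$ if and only if $h$ is trivial on $I_j$ and $d_j(h)(\Frob_q)=0$.
\item[(ii)] Suppose $q$ splits completely in $E$, $i\in I$, and $t-\theta_i$ is a nonzero $N$-th power in the maximal ideal of $\OO_q$. Then all classes in $H_1$ specialize to zero at $q$. The image $L_q$ of $A_t(K_q)$ in $K_q^*\otimes M$, which is the kernel of $\iota$, satisfies
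$$\OO_q^*\otimes M_i\subset L_q\subset K_q^*\otimes M_i.$$
\item[(iii)] In the situation of (ii), let $z\in L_q$. Then $v_q(z)\in M_i^\perp$. If $v_q(z)\ne0$, then $c\cup z\ne0$ for every $c\in\OO_q^*\otimes M$ such that $c_{(i)}$ is nontrivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Abhyankar's lemma, substituting $t$ for $s$ identifies the tame Galois group of $K_q$ with the fundamental group of $\OO_q((s-\theta_j))$, compatibly with inertia. So $h_t$ is unramified if and only if $h$ is trivial on $I_j$. In that case $d_j(h)$ is unramified at $q$, and $h_t$ lies in $H^1(\mathbb F_q,W^{I_j})$. By Lang's theorem $H^1(\mathbb F_q,W_j^0)=0$, so this group is $H^1(\mathbb F_q,\Phi_j)=\Phi_j$.

(ii) The trivializations of the classes in $H_1$, and the semistable model, over the curve with coordinate $(s-\theta_i)^{1/N}$ spread out over the $S$-integers of $E$. So the classes vanish at $q$, and $A_t$ is semistable at $q$ with split toric part. Moreover $M_i$ is the $p$-torsion of the identity component of the reduction. The first inclusion follows from Lang's theorem for this component. For the second, write $A_t=\mathcal G/\Lambda$ by Raynaud's uniformization. The lattice $\Lambda$ is constant, so every point of $A_t(K_q)$ lifts to $\mathcal G(K_q)$. Its Kummer class then comes from $\mathcal G[p]=M_i$.

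(iii) By Tate duality $L_q$ is isotropic, so $z$ is orthogonal to $\OO_q^*\otimes M_i$. Both assertions now follow from the formula for the tame Hilbert symbol.
\end{proof}

We enlarge $S$ once more. Let $h$ be one of the finitely many elements of $H_0+\iota(\Delta\otimes M)$ which are not in $G$. Then $d_j(h)\ne0$ for some $j$. We choose a new prime $v$ with $d_j(h)(\Frob_v)\ne0$, add it to $S$, and put $\Omega_v=\{t:v(t-\theta_j)=1\}$. At the remaining places of $S$ we choose $\Omega_v$ arbitrarily. By Lemma \ref{lem:local}(i), if $t\in\Omega_v$ for all $v\in S$, then
\begin{equation}\label{eq:killed}
h\in H_0+\iota(\Delta\otimes M)\text{ and }h_t\text{ satisfies the local conditions at }S\ \Longrightarrow\ h\in G.
\end{equation}

\subsection{Choosing the set of primes}

We choose two primes $q_i,q_i'$ and an element $w_i\in K^*$ for each $i\in I$ in turn. Infinitely many primes split completely in the field generated over $E$ by the $p$-th roots of the elements $w$ already chosen, and each of them is principal in $\OO_S$. By the pigeonhole principle, two new such primes $q_i,q_i'$ have generators whose quotient $w_i$ is a $p$-th power at all places of $S$ and at all the primes already chosen. Put $E'=E(w_i^{1/p}:i\in I)$.

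An \emph{auxiliary set} is a finite set $T$ consisting of $S$, the primes $q_i,q_i'$, and some further primes which split completely in $E'$. Each prime of $T\setminus S$ is given a \emph{type} in $I$, and $q_i,q_i'$ have type $i$. Note that $w_i$ is a $p$-th power at every place of $T\setminus\{q_i,q_i'\}$. We put
$$H_T=H_0+\iota(\OO_T^*\otimes M).$$
This is a finite subgroup of $\NN$, and $pH_T\subset G_0\subset H_T$. We fix a finite set $T^+\supset T$ which can serve as $S'$ in Theorem \ref{thm:formula} for all $g\in G_0$ and $h\in H_T$.

\begin{definition}
A \emph{$T$-pair} is a pair $(a,b)\in\OO_T^2$ satisfying the following conditions, where $t=a/b$.
\begin{enumerate}
\item[(P1)] We have $t\in\Omega_v$ for $v\in S$.
\item[(P2)] At each $q\in T\setminus S$ of type $i$, the element $b$ is a unit and $t-\theta_i$ is a nonzero $N$-th power in the maximal ideal. Moreover, $b$ is a $p$-th power at $q_i$ but not at $q_i'$.
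\item[(P3)] The $\ell_j=\ell_j(a,b)$ generate distinct prime ideals $P_j$ of $\OO_T$, and $P_j\notin T^+$.
\end{enumerate}
\end{definition}

Such pairs exist: we apply Theorem \ref{thm:kai} to $T^+$, asking that the $\ell_j$ be units at $T^+\setminus T$. For a $T$-pair, $t-\theta_j$ has valuation one at $P_j$. At places outside $T\cup\{P_1,\dots,P_n\}$, the variety $A_t$ has good reduction and the classes in $H_1+H_T$ specialize to unramified, hence trivial, classes.

At the primes of $T\setminus S$, every $\ell_j/b$ is a $p$-th power. So Hilbert reciprocity gives
\begin{equation}\label{eq:eps}
(w_i,\ell_j)_{P_j}=-(w_i,b)_{q_i'}=:\epsilon_i\ne0,
\end{equation}
and this does not depend on $j$.

\begin{lemma}\label{lem:geometric}
Let $(a,b)$ be a $T$-pair. Suppose $x\in\Sel(A_t)$ and $px=g_t$ with $g\in G_0$. Then $x=h_t$ for some $h\in H_T$.
\end{lemma}

\begin{proof}
The class $\tilde g$ exists, and $x=\tilde g_t+\iota(z)$ for some $z\in K^*\otimes M$. The class $z$ is unramified outside $T$ and the $P_j$, so
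$$z=c+\sum_j\ell_j\otimes m_j,\qquad c\in\OO_T^*\otimes M,\quad m_j\in M.$$
By Lemma \ref{lem:local}(ii), $z_{(i)}$ is trivial at $q_i$ and $q_i'$. Hence $(w_i,z_{(i)})_v=0$ for all $v\in T$. Reciprocity and \eqref{eq:eps} give $\sum_jm_j\in M_i$. This holds for all $i\in I$, so $\sum_jm_j=0$. Thus $x=h_t$, where $h=h_1+\iota(c)$ and $h_1=\tilde g+\iota(\sum_j(\ell_j/\ell_1)\otimes m_j)\in H_1$. Lemma \ref{lem:local}(i) at the primes $P_j$ shows that $h\in\NN$, so $h_1\in H_0$.
\end{proof}

\begin{lemma}\label{lem:detect}
Let $(a,b)$ be a $T$-pair, and let $h=h_0+\iota(c)$ with $h_0\in H_0$ and $c\in\OO_T^*\otimes M$. Suppose $h_t\in\Sel(A_t)$ and $h\notin G$. Then for some $i\in I$ the element $c_{(i)}$ is not a $p$-th power in $E'$.
\end{lemma}

\begin{proof}
Suppose not. By Kummer theory and \eqref{eq:basis}, we have $h=h_2+\iota(z)$ with $h_2\in H_0+\iota(\Delta\otimes M)$ and $z=\sum_{i\in I}w_i\otimes m_i$. As $z$ is trivial at $S$, we get $h_2\in G$ from \eqref{eq:killed}. By Lemma \ref{lem:local}, the class $h_2$ specializes to zero at every $q_i$ and every $P_j$. The same is then true of $\iota(z)$.

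At $q_i$, Lemma \ref{lem:local}(iii) gives $m_i\in M_i^\perp$. At $P_j$ with $j\in I$, Lemma \ref{lem:local}(i) and \eqref{eq:eps} give $\sum_i\epsilon_im_i\in M\cap W_j^0\subset M_j$. Hence $\sum_i\epsilon_im_i=0$. The lines $M_i^\perp$ are independent, so all $m_i$ vanish. Then $h=h_2\in G$, a contradiction.
\end{proof}

\subsection{Removing the extra classes}

For a $T$-pair we define
\begin{align*}
G_0(t)&=\{g\in G_0:g_t\in\Sel(A_t)\},\\
\Sigma_T(t)&=\{h\in H_T:h_t\in\Sel(A_t)\text{ and }\langle g_t,h_t\rangle_{CT}=0\text{ for all }g\in G_0(t)\}.
\end{align*}

\begin{proposition}\label{prop:minimal}
There are an auxiliary set $T$ and a $T$-pair such that $\Sigma_T(t)\subset G$.
\end{proposition}

\begin{proof}
Choose $T$ and $(a,b)$ so that $\Sigma_T(t)$ has the least possible order. Suppose that it contains an element $h=h_0+\iota(c)$ which is not in $G$. By Lemma \ref{lem:detect} and Chebotarev's theorem, there are $i\in I$ and a prime $q\notin T^+$, split completely in $E'$, at which $c_{(i)}$ is not a $p$-th power. Let $T'=T\cup\{q\}$, where $q$ has type $i$.

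For $g\in G_0(t)$ and $v\in T^+$, fix a $K_v$-point of $\tilde X_g$ over $(a,b)$. By Theorem \ref{thm:kai} there is a $T'$-pair $(a',b')$ which approximates $(a,b)$ at $T^+$, in the sense of that theorem. Let $t'=a'/b'$ and let $P_j'$ be its primes. If the approximation is close enough, the following hold at each $v\in T^+$.
\begin{itemize}
\item The quotients $\ell_j(a',b')/\ell_j(a,b)$ are $p$-th powers, and they are units if $v$ is finite.
\item A class in $H_T$ satisfies the local condition for $t'$ if and only if it does so for $t$.
\item For $g\in G_0(t)$ there is a $K_v$-point $x_{g,v}$ over $(a',b')$ at which every $B_{g,f}$, $f\in H_T$, has the same value as at the fixed point over $(a,b)$.
\end{itemize}
For $v\notin T^+$ let $x_{g,v}$ be an $\OO_v$-point over $(a',b')$. By Theorem \ref{thm:formula}(i),
\begin{equation}\label{eq:same}
\sum_v\inv_vB_{g,f}(x_{g,v})=\langle g_t,f_t\rangle_{CT}
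\end{equation}
for all $g\in G_0(t)$ and all $f\in H_T$ with $f_t\in\Sel(A_t)$. We show that $\Sigma_{T'}(t')$ is a proper subgroup of $\Sigma_T(t)$, which is a contradiction.

We first consider classes $f\in H_T$. The character $d_j(f)$ is killed by $p$ and is unramified outside $T$, so it factors through the Galois group of $K((\OO_T^*)^{1/p})/K$. By reciprocity, $P_j$ and $P_j'$ have the same Frobenius element in this group. Here the new prime $q$ contributes nothing, because $p$ divides $v_q(\ell_j(a',b'))$. It follows from Lemma \ref{lem:local}(i) that
\begin{equation}\label{eq:transfer}
f_t\in\Sel(A_t)\iff f_{t'}\text{ satisfies the local conditions at all }v\ne q.
\end{equation}
The classes in $G_0$ specialize to zero at $q$, so $G_0(t')=G_0(t)$. With \eqref{eq:same} this gives $\Sigma_{T'}(t')\cap H_T\subset\Sigma_T(t)$. The inclusion is strict. Indeed, $h_{t'}=\iota(c)$ at $q$, and this is nontrivial by Lemma \ref{lem:local}(ii).

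Now suppose there is a class $h'\in\Sigma_{T'}(t')$ which is not in $H_T$. Then $h'=f+\iota(\varpi\otimes m)$, where $f\in H_T$, $\varpi$ generates $q$ in $\OO_S$, and $m\ne0$. Put $g=ph'=pf$. Both $g$ and $ph$ lie in $G_0(t)=G_0(t')$. Let $X$ be the fibre of $\tilde X_g$ over $(a',b')$, and let $B$ be the restriction of $B_{g,h}$ to $X$. Since $h\in\Sigma_T(t)$, equation \eqref{eq:same} gives
\begin{equation}\label{eq:first}
\sum_v\inv_vB(x_{g,v})=0.
\end{equation}
The torsor $Y$ of $h'_{t'}$ is a $p$-covering of $X$, namely the twist of the fibre of $Y_f$ by $\pm\varpi\otimes m$. It has points everywhere locally. Let $y_v\in X(K_v)$ be their images. Since $h'\in\Sigma_{T'}(t')$, Remark \ref{rem:facts}(i) gives
\begin{equation}\label{eq:second}
\sum_v\inv_vB(y_v)=\langle h'_{t'},(ph)_{t'}\rangle_{CT}=0.
\end{equation}
For $v\ne q$ the class $h_{t'}$ satisfies the local condition by \eqref{eq:transfer}, so $B$ is constant on $X(K_v)$. Comparing \eqref{eq:first} and \eqref{eq:second}, we get $B(x_{g,q})=B(y_q)$.

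On the other hand, $B$ represents $\iota(c)$ over $K_q$, and $[Y](y_q)=0$. By Remark \ref{rem:facts}(ii),
$$B(x_{g,q})-B(y_q)=\pm\,c\cup[Y](x_{g,q}).$$
The class $[Y](x_{g,q})$ lies in $L_q$, because $Y(K_q)\ne\emptyset$. Its valuation is $\pm m\ne0$, by Theorem \ref{thm:formula}(ii). So the right hand side is nonzero by Lemma \ref{lem:local}(iii). Hence $h'$ does not exist, as required.
\end{proof}

\begin{theorem}\label{thm:selmer}
Let $A$ be admissible. For a dense set of $t\in U(K)$, specialization is an isomorphism from $D$ onto the maximal divisible subgroup of $\Sel(A_t)$. In particular, $\rank A(F)\le\rank A_t(K)\le\tau$ for these $t$.
\end{theorem}

\begin{proof}
Take $t$ as in Proposition \ref{prop:minimal}. We claim that every $x\in\Sel(A_t)$ which is orthogonal to $G_0(t)_t$ lies in $D_t+G_0(t)_t$. By induction on the order of $x$, we may assume that $px$ lies in this group. The group $D_t$ is divisible and lies in $\Sel(A_t)$ by Lemma \ref{lem:dR}. So after subtracting an element of $D_t$ from $x$, we have $px=g_t$ with $g\in G_0$. By Lemma \ref{lem:geometric}, $x=h_t$ with $h\in H_T$. Then $h\in\Sigma_T(t)\subset G$, and the claim follows. Since $G_0$ is finite, the maximal divisible subgroup of $\Sel(A_t)$ is $D_t$. The sets $\Omega_v$ at the start of this section were arbitrary, so this holds for a dense set of $t$.

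Let $\Pi$ be the Galois group of the smallest extension of $F(W)$ over which all classes in $D$ become trivial, taken over $F$. It is an extension of a closed subgroup of $\operatorname{Aut}(W)$ by a closed subgroup of $\Hom(D,W)$, and so is a compact $p$-adic Lie group. For $t$ outside a thin set, the specialization map $G_K\to\Pi$ is surjective \cite[Section 10.6]{ser1}. Then $D\to D_t$ is injective.
\end{proof}

\section{The Rational Points}

Let $Y\subset A$ be a closed subvariety, defined over $F$ and possibly reducible. We assume that $Y$ is \emph{coset-free}, meaning that $Y_{\bar F}$ contains no translate of a nonzero abelian subvariety. Let $Y_t$ be the fibre of the closure of $Y$ in $\mathcal A_U$.

Since $A$ has no isotrivial part, the group $A(\bar K(s))$ is finitely generated, and it does not change when $\bar K$ is replaced by a larger algebraically closed field. Let $Z$ be the set of points of $Y(\bar F)$ which have a nonzero multiple in this group. By the Mordell-Lang theorem for function fields \cite{bui}, \cite{hru}, the set $Z$ is finite. We view it as a finite $F$-scheme.

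\subsection{The Manin map}

Let $\tilde A$ be the universal vector extension of $A$. Its Lie algebra $\mathcal H$ is the de Rham homology of $A$. It carries the Gauss-Manin connection $\nabla$, and $\mathcal H/\Fil^0=\operatorname{Lie}A$. Let $R\supset F$ be a field with a derivation $\partial$ extending $d/ds$. There is a logarithmic derivative $\tilde A(R)\to\mathcal H_R$, which induces the \emph{Manin map}
$$\mu:A(R)\to\mathcal H_R/\nabla_\partial(\Fil^0\mathcal H_R).$$
For an analytic family of points $P$, with a lift $\tilde P$ to $\tilde A$, the element $\mu(P)$ is the class of $\nabla_\partial\log\tilde P$. We use two theorems, both of which need $A$ to have no isotrivial part.
\begin{itemize}
\item A point of $\ker\mu$ which is algebraic over $k(s)$, for a field of constants $k$, is torsion. This is Manin's theorem of the kernel \cite{man}, \cite{col}, \cite{cha}.
\item If $R$ is differentially closed, then $\ker\mu$ is a differential algebraic group of finite dimension, and each of its cosets meets a coset-free subvariety in a finite set. This is due to Buium \cite{bui}, see also \cite{hru}.
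\end{itemize}

\begin{lemma}\label{lem:manin}
Let $k\supset K$ be a field of constants of $R$ and let $\eta\in\mathcal H_{k(s)}$. If $P\in Y(R)$ and $\mu(P)$ is the class of $\eta$, then $P\in Z$.
\end{lemma}

\begin{proof}
We may assume that $R$ is differentially closed. By Buium's theorem, the equation $\mu(P)=\eta$ has finitely many solutions in $Y(R)$. The equation is defined over the differential field $k(s)$, so these solutions are algebraic over $k(s)$. The conjugates of $P$ over $\bar k(s)$ are solutions too, so they differ from $P$ by torsion points, by Manin's theorem. Hence a nonzero multiple of $P$ lies in $A(\bar k(s))=A(\bar K(s))$.
\end{proof}

\subsection{The logarithm of a generic Selmer class}

Let $v\mid p$ and $\xi\in T_pD$. By Lemma \ref{lem:dR}, the logarithm $\log\xi_t\in\operatorname{Lie}A_t$ is defined for $t\in U(K_v)$. We do not assume that $\xi$ comes from $A(F)\otimes\Z_p$, which would be a case of the Tate conjecture. The next lemma shows that it behaves analytically as if it did.

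\begin{lemma}\label{lem:analytic}
Every point of $U(K_v)\setminus\{\infty\}$ lies in a closed disc $\mathbb D$ with the following property. For each $\xi\in T_pD$ there is an analytic section $\nu_\xi$ of $\mathcal H$ on $\mathbb D$, linear in $\xi$, such that $\nu_\xi(t)\equiv\log\xi_t\bmod\Fil^0$ for $t\in\mathbb D(K_v)$ and
$$\nabla_{d/ds}\nu_\xi=\eta_\xi\quad\text{for some }\eta_\xi\in\mathcal H_{K_v(s)}.$$
\end{lemma}

\begin{proof}
It suffices to treat the elements of a basis of $T_pD$. By Lemma \ref{lem:dR} and \cite{lz}, the local system $\mathcal E_\xi$ is de Rham. By \cite[Theorem 1.1]{dllz} it gives an extension $0\to\mathcal H\to\mathcal E_{dR}\to\OO\to0$ of algebraic filtered connections on the affine curve $U_{K_v}$. Let $e$ be an algebraic section of $\Fil^0\mathcal E_{dR}$ which lifts $1$.

As $\xi_t$ is a Kummer class, $1$ has a unique Frobenius invariant lift $e'(t)\in D_{\mathrm{cris}}(\mathcal E_{\xi,t})$. Up to a fixed sign, $\log\xi_t$ is the class of $e(t)-e'(t)$ \cite[Section 3]{bk}. By Shimizu's theorem \cite{shi}, a de Rham local system is horizontal semistable on a small disc, after a finite extension of $K_v$. So on this disc, parallel transport identifies the $(\varphi,N)$-modules of the stalks. By uniqueness $e'$ is horizontal. We take $\nu_\xi=\pm(e-e')$ and $\eta_\xi=\pm\nabla_{d/ds}e$.
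\end{proof}

\begin{lemma}\label{lem:finite}
For each $\xi\in T_pD$, the following set is finite:
$$\mathcal B_v(\xi)=\{t\in\mathbb D(K_v):\log P=\log\xi_t\text{ for some }P\in Y_t(K_v)\setminus Z_t\}.$$
\end{lemma}

\begin{proof}
The $K_v$-points of the closure of $Y$ above $\mathbb D$ form a compact set. Near each of them, $\log P\equiv\nu_\xi(t)\bmod\Fil^0$ is an analytic equation. So the solutions $(t,P)$ lie on finitely many irreducible reduced affinoids on which the equation holds identically. An affinoid on which $t$ is constant contributes at most one value of $t$.

Suppose $t$ is not constant on one of these affinoids, and let $R$ be its function field. Then $dt\ne0$, so there is a continuous $K_v$-derivation $\partial$ of $R$ with $\partial t=1$. The tautological point $P\in Y(R)$ satisfies $\mu(P)=\eta_\xi$ by Lemma \ref{lem:analytic}. By Lemma \ref{lem:manin} we have $P\in Z$. So the affinoid lies in the closure of $Z$ and contributes nothing.
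\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $A$ be an admissible abelian variety over $F=K(s)$, and suppose $[K:\Q]>\tau$. Let $C$ be a projective variety over $F$, possibly reducible, with a finite morphism to $A$ whose image is coset-free. Fix a model of $C$ over a nonempty open subset of $\pp^1$. Then for a dense set of $t\in K$ we have
$$C_t(K)=\{P(t):P\in C(F)\},$$
and $\Sel(A_t)$ has corank $\tau$. The degree condition holds whenever $[K:\Q]>2(n-2)\dim A$.
\end{theorem}

\begin{proof}
Let $Y$ be the image of $C$. Suppose we are given nonempty open subsets of $\pp^1(K_v)$ at finitely many places, which we may assume include those above $p$. For $v\mid p$, choose a disc $\mathbb D_v$ as in Lemma \ref{lem:analytic} whose $K_v$-points lie in the given set. Then $\mathcal D=\prod_{v\mid p}\mathbb D_v(K_v)$ is a compact $\Q_p$-analytic manifold of dimension $[K:\Q]$. Consider
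$$\mathcal B=\{(\xi,(t_v))\in T_pD\times\mathcal D:\ t_v\in\mathcal B_v(\xi)\text{ for all }v\mid p\}.$$
This is the projection of a subset of a compact $p$-adic manifold which is defined locally by analytic equations and inequations. So it is subanalytic in the sense of Denef and van den Dries \cite{dvd}. Its fibres over $T_pD\cong\Z_p^\tau$ are finite by Lemma \ref{lem:finite}. By the dimension theory of \cite[Section 3]{dvd}, the set $\mathcal B$, its image in $\mathcal D$ and the closure of this image all have dimension at most $\tau$. Since $\tau<[K:\Q]$, there is a nonempty open set $\mathcal D'\subset\mathcal D$ which misses the image of $\mathcal B$.

Let $Z'\subset C$ be the preimage of $Z$, which is finite over $F$. By Hilbert's irreducibility theorem, for $t$ outside a thin set, every $K$-point of $Z'_t$ is the specialization of an $F$-point of $Z'$. We add to this thin set the finitely many points over which the model of $C$ does not map to $\mathcal A_U$ compatibly with $Z'$ and $Z$. We now choose $t$ as in Theorem \ref{thm:selmer}, outside the thin set, lying in $\mathcal D'$ and in the other given open sets.

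Let $P\in Y_t(K)$. Its Kummer class lies in $T_p\Sel(A_t)=T_pD_t$, so it equals $\xi_t$ for some $\xi\in T_pD$. Hence $\log P=\log\xi_t$ at every $v\mid p$. Since $t\in\mathcal D'$, we have $t\notin\mathcal B_v(\xi)$ for at least one $v$. This forces $P\in Z_t$. So every point of $C_t(K)$ lies in $Z'_t$, and is the specialization of a point of $C(F)$.
\end{proof}

\begin{corollary}\label{cor:hyp}
Let $C$ be the curve \eqref{eq:curve} and suppose that its collision graph is connected. There is a finite extension $K_0/K$ with the following property. For every number field $L\supset K_0$, there is a dense set of $t\in L$ such that
\begin{enumerate}
\item[(i)] $C_t(L)=\{P(t):P\in C(L(s))\}$;
\item[(ii)] every closed point of $C_t$ of degree less than $g$ over $L$ is either stable under the hyperelliptic involution or the specialization of an effective divisor on $C$ defined over $L(s)$.
\end{enumerate}
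\end{corollary}

\begin{proof}
Let $J$ be the Jacobian of $C$ and take $p=2$. Condition (H1) holds. At a point $\theta$ which gives an edge $e=\{i,j\}$, the stable reduction of $C$ is irreducible with one node. So $\theta$ is nodal. Its vanishing cycle $\delta_e\in T_2J$ reduces to the point $(\omega_i,0)-(\omega_j,0)$ of $J[2]$, and $M_\theta$ is the orthogonal complement of this point. The graph is connected, so these points span $J[2]$ and (H3) holds. We choose $K_0$ so that (H2) holds and $[K_0:\Q]>2(n-2)g$.

Next we show that $J_{\bar F}$ is simple. The rational Tate module of an abelian subvariety is stable under a nontrivial transvection along each $\delta_e$. So it contains $\delta_e$ or is orthogonal to $\delta_e$. The $\delta_e$ span $V$, and two of them pair nontrivially if their edges have exactly one vertex in common. By connectedness, the Tate module is $0$ or $V$.

For $1\le d<g$, let $\Theta_d\subset J$ be the image of $\operatorname{Sym}^dC$, using a Weierstrass point as base point. As $J_{\bar F}$ is simple, $\Theta_d$ is coset-free. We apply Theorem \ref{thm:main} over $L$ to the disjoint union of the $\Theta_d$. The case $d=1$ is (i). For (ii), let $Q$ be a closed point of degree $d<g$ which is not stable under the involution. Its class is the specialization of a point of $\Theta_d(L(s))$, and this point is represented by an effective divisor $Q'$ over $L(s)$. Since $Q$ is reduced and contains no pair of points exchanged by the involution, we have $h^0(Q)=1$. Hence $Q=Q'_t$.
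\end{proof}

\section{Worked Example}

Let $a_1,\dots,a_6$ be rational numbers such that the fifteen sums $a_i+a_j$, $i<j$, are distinct, for instance $1,2,4,8,16,32$. Consider the genus two pencil
$$C:\ y^2=\prod_{i=1}^6(x-a_is+a_i^2),$$
with Jacobian $J$. Here $\omega_i-\omega_j=(a_i-a_j)(s-a_i-a_j)$. So there are fifteen bad fibres, at the rational points $s=a_i+a_j$, and the reduction at infinity is good. Each bad fibre is nodal with component group $\Z/2$, and the collision graph is complete. Hence $J$ is admissible for $p=2$ over every number field $K$.

Let $f(u)=\prod_i(u-a_i)$, let $J'$ be the Jacobian of $y^2=f(u)$, and let $\rho\in\{1,2,3,4\}$ be the rank of the N\'eron-Severi group of $J'$ over $K$. The substitution $s=u+u'$, $x=uu'$ turns the equation of $C$ into $y^2=f(u)f(u')$. So the minimal regular model of $C$ is the desingularized Kummer surface of $J'$, blown up at the two base points of the pencil. Its Picard number over $K$ is $18+\rho$, and it satisfies the Tate conjecture by the theorem of Faltings for $J'$. A section and the components of the fibres span a lattice of rank $2+15$. The Shioda-Tate formula therefore gives
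$$\tau=\rank J(K(s))=1+\rho.$$
This is at least the genus. By Silverman's specialization theorem, the rank condition in the method of Chabauty fails for all but finitely many fibres.

The finite set $C(K(s))$ contains the six Weierstrass points, the two points at infinity and the two points
$$\Big(s^2/4,\ \pm\prod_{i=1}^6(s/2-a_i)\Big).$$
Since $\tau\le5$, Theorem \ref{thm:main} applies over every number field $K$ of degree at least $6$. It shows that, for a dense set of $t\in K$, the group $J_t(K)$ has rank exactly $1+\rho$ and every point of $C_t(K)$ is the specialization of a point of $C(K(s))$.

\end{document}
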